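\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{Proposition}[thm]{Proposition}
\newtheorem{Corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[thm]{Definition}
\newtheorem{Remark}[thm]{Remark}
\newtheorem{Assumption}[thm]{Assumptions}
\newtheorem{say}[thm]{}
\numberwithin{equation}{section}

\newcommand{\p}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}
\title[Symmetric differentials on Fano complete intersections]{Twisted symmetric differentials on Fano complete intersections}
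\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we determine all pairs $(m,t)$ such that $\Sym^m\Omega^1_X(t)$ has a nonzero section, where $X$ is any smooth Fano complete intersection whose dimension exceeds its codimension. The answer is given by covariants of binary forms. It yields the pseudoeffective threshold of the cotangent bundle, which is $2d/(d+2)$ for Fano hypersurfaces of degree $d\geq 4$. When the family of lines on $X$ has the expected dimension, we describe the algebra of all twisted symmetric differentials as a ring of $\SL_2$-invariants. It follows that the projectivized cotangent bundle of a smooth Fano hypersurface of dimension at least three is a Mori dream space.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Symmetric differentials are a basic measure of the positivity of the cotangent bundle. A Fano manifold has none, but acquires some after a sufficiently positive twist, and one would like to know exactly which twists suffice. For complete intersections, vanishing theorems go back to \cite{Sa}, \cite{BR} and \cite{Sch}. They leave a wide gap between the twists where sections are known to vanish and those where sections obviously exist. In this paper we close this gap for Fano complete intersections whose dimension exceeds their codimension.

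\begin{Definition}
Let $X\subset\p^N$ be a smooth projective variety of dimension $n\geq 2$. Its \emph{algebra of twisted symmetric differentials} is
$$
R(X)=\bigoplus_{m\geq 0,\ t\in\Z}R_{m,t},\qquad R_{m,t}=H^0\big(X,(\Sym^m\Omega^1_X)(t)\big).
$$
Let $\p(\Omega^1_X)$ be the variety of tangent directions of $X$. We write $\zeta$ for its tautological class, and $H$ for the pullback of the hyperplane class. Then $R_{m,t}$ is the space of sections of $m\zeta+tH$. The \emph{pseudoeffective threshold} of $\Omega^1_X$ is
$$
\tau(X)=\min\{s\in\mathbb{R}\ |\ \zeta+sH \text{ is pseudoeffective}\}.
$$
\end{Definition}

If $X$ is a complete intersection and $n\geq 3$, then $R(X)$ is the Cox ring of $\p(\Omega^1_X)$, and the pseudoeffective cone of $\p(\Omega^1_X)$ is spanned by $H$ and $\zeta+\tau(X)H$.

\begin{say}[Subvarieties of projective spaces]\label{known}
The forms $z_idz_j-z_jdz_i$ generate $\Omega^1_X(2)$, so $R_{m,t}\neq 0$ for $t\geq 2m$. On the other hand, Schneider proved that $R_{m,t}=0$ for $t<m$ when $2n>N$ \cite{Sch}. Thus $1\leq\tau(X)\leq 2$ in this range. The borderline case $t=m$ is governed by the quadrics containing $X$ (see \cite{BDO}, \cite{DL} and \cite{Et}).

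Much less is known for $m<t<2m$. Gounelas and Ottem computed $\tau(X)$ for many K3 surfaces, and found $\tau(X)=4/3$ for quartic surfaces of Picard number one \cite{GO}. H\"oring, Liu and Shao proved that the tangent bundle of a cubic surface is not pseudoeffective, which amounts to $\tau(X)>1$ \cite{HLS}. Brotbek \cite{Br} and Etesse \cite{Et} express cohomology groups of twisted symmetric powers on complete intersections in terms of the defining equations. To our knowledge, neither $\tau(X)$ nor the finite generation of $R(X)$ was known for any Fano hypersurface of degree $d\geq 3$ and dimension $n\geq 3$. In general one cannot expect good behavior. The dimension of a space of symmetric differentials may jump in smooth families (\cite{BDO}, \cite{Br}), and the projectivized cotangent bundle of a toric manifold need not be a Mori dream space \cite{GHPS}.
\end{say}

Let $X\subset \p^N$ be a smooth Fano complete intersection of multidegree $d=(d_1,\ldots,d_c)$, with $2\leq d_1\leq\cdots\leq d_c$, and of index $\iota_X=N+1-\sum d_i\geq 1$. We assume that $n>c$, as in Schneider's theorem. Among Fano complete intersections, this excludes only the intersections of $n$ quadrics in $\p^{2n}$. We address three problems.
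\begin{enumerate}
\item[-] Decide for which pairs $(m,t)$ the space $R_{m,t}$ is nonzero.
\item[-] Compute the threshold $\tau(X)$.
\item[-] Describe the algebra $R(X)$.
\end{enumerate}

A general tangent line of $X$ meets the $i$-th defining hypersurface in $d_i-2$ further points. The answers come from the invariant theory of these residual points.

\begin{Definition}
Let $S_k$ be the space of binary forms of degree $k$, and set $G=\bigoplus_{i=1}^cS_{d_i-2}$. A \emph{covariant} of $G$ of \emph{degree} $b=(b_1,\ldots,b_c)$ and \emph{order} $r$ is a nonzero $\SL_2$-equivariant polynomial map $G\to S_r$ that is homogeneous of degree $b_i\geq 0$ on the $i$-th summand. We write $|b|=\sum b_i$ and $d\cdot b=\sum d_ib_i$.
\end{Definition}

Our main result solves the first problem, with no generality assumption on $X$.

\begin{thm}\label{criterion}
Let $X$ be a smooth Fano complete intersection of multidegree $d$ with $n>c$, and let $m\geq 0$ and $t$ be integers. Then $R_{m,t}\neq 0$ if and only if $G$ has a covariant whose degree $b$ and order $r$ satisfy
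\begin{equation}\label{eq:crit}
k:=t-2m+2|b|\ \geq\ 0 \qquad\text{and}\qquad |r-k|\ \leq\ t-d\cdot b .
\end{equation}
\end{thm}

In particular, the answer depends neither on the equations of $X$ nor on its dimension. Minimizing $t/m$ gives the threshold.

\begin{thm}\label{threshold}
Let $X$ be as in Theorem \ref{criterion}. Then
$$
\tau(X)=
\begin{cases}
\dfrac{2d_1}{d_1+2} & \text{if } d_1\neq 3,\\[3mm]
\dfrac{4}{3} & \text{if } d_1=3 \text{ and } c=1,\\[3mm]
\dfrac{4d_2-6}{3d_2-4} & \text{if } d_1=3 \text{ and } c\geq 2.
\end{cases}
$$
Moreover, a positive multiple of $\zeta+\tau(X)H$ is effective.
\end{thm}

Next we consider the whole algebra. Let $F(X)$ be the Fano scheme of lines on $X$. Its expected dimension is $n+\iota_X-3$, and this is its dimension when $X$ is general.

\begin{thm}\label{ring}
Let $X=\{F_1=\cdots=F_c=0\}$ be as in Theorem \ref{criterion}, and suppose that $F(X)$ has the expected dimension. Consider the affine scheme
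$$
W=\big\{(P,g,\ell)\in \Hom(\C^2,\C^{N+1})\times G\times S_1\ \big|\ F_i\circ P=\ell^2g_i \text{ for all } i\big\}.
$$
Then $W$ is an integral complete intersection, and
$$
R(X)\ \cong\ \C[W]^{\SL_2}.
$$
In particular, $R(X)$ is finitely generated.
\end{thm}

Proposition \ref{dimension} turns this into a closed formula for $\dim R_{m,t}$. By Proposition \ref{converse}, the formula fails whenever $F(X)$ has excess dimension.

The Debarre--de Jong conjecture asserts that $F(X)$ has the expected dimension for every smooth Fano hypersurface. It was proved for $N\geq 2d-4$ by Beheshti and Riedl \cite{BeR}, and in general in a recent preprint of Yu \cite{Yu}. We use it only in parts (2) and (3) of the following statement.

\begin{Corollary}\label{hyp}
Let $X\subset\p^{n+1}$ be a smooth hypersurface of degree $d$, with $3\leq d\leq n+1$.
\begin{enumerate}
\item We have $\tau(X)=4/3$ if $d=3$, and $\tau(X)=2d/(d+2)$ if $d\geq 4$.
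\item The algebra $R(X)$ is finitely generated, and $\dim R_{m,t}$ depends only on $n$, $d$, $m$ and $t$. If $n\geq 3$, then $\p(\Omega^1_X)$ is a Mori dream space.
\item If $d\geq 4$, then $\bigoplus_{t=\tau(X)m}R_{m,t}$ is isomorphic to the ring of invariants of binary forms of degree $d-2$.
\item If $d\geq 4$ and $d^2>2n+4$, then the anti-canonical class of $\p(\Omega^1_X)$ is not pseudoeffective.
\end{enumerate}
\end{Corollary}

By (4), finite generation in (2) is not a case of the finite generation of Cox rings of log Fano varieties.

Two ingredients of the proofs are well known. Symmetric differentials can be viewed as functions on the tangent bundle of the affine cone that are invariant under an additive group (compare \cite{BDO}, \cite{Br} and \cite{Et}). Invariants of the additive group become $\SL_2$-invariants once a nonzero linear form $\ell$ is adjoined, by the transfer principle of Roberts and Grosshans \cite{Gr}. Our main point is that, when $X$ is Fano, these invariants extend across a suitable part of the locus $\ell=0$. Their leading terms there are functions on a space of parametrized lines in $X$, and this bounds the twist.

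In Section \ref{sec:tangent} we identify twisted symmetric differentials with invariant functions on an open subset of $W$. Section \ref{sec:lines} contains the extension argument and the vanishing half of Theorem \ref{criterion}. In Section \ref{sec:algebra} we prove Theorem \ref{ring} and finish the proof of Theorem \ref{criterion}. We compute the thresholds in Section \ref{sec:threshold}. Section \ref{sec:hyp} treats hypersurfaces, and shows what goes wrong without our assumptions.

\subsection*{Notation and Conventions}
The ground field is $\C$. For a vector space $V$, we write $\p(V)$ for the space of its one-dimensional subspaces. For a scheme $Z$, possibly non-reduced, we write $\sO(Z)=H^0(Z,\sO_Z)$, or $\C[Z]$ when $Z$ is affine.

\section{Tangent lines and binary forms}\label{sec:tangent}

In this section we introduce the scheme $W$ and relate it to $R(X)$. The following assumptions are in force through Section \ref{sec:threshold}.

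\begin{Assumption}\label{ass}
The variety $X\subset\p^N=\p(V)$ is a smooth complete intersection of dimension $n=N-c$, defined by forms $F_1,\ldots,F_c$ of degrees $2\leq d_1\leq\cdots\leq d_c$. We have $\iota_X\geq 1$ and $1\leq c<n$. We denote by $\widehat X\subset V$ the affine cone over $X$.
\end{Assumption}

\begin{say}[Binary forms]\label{binary}
Let $U=\C^2$, with basis $e_0,e_1$ and dual coordinates $u_0,u_1$, so that $S_k=\Sym^kU^*$. The $S_k$ are the irreducible $\SL(U)$-modules, and they are self-dual. By the Clebsch--Gordan formula,
\begin{equation}\label{eq:CG}
(S_e\otimes S_r\otimes S_k)^{\SL(U)}\neq 0 \iff |r-k|\leq e\leq r+k \ \text{ and } \ e\equiv r+k \bmod 2 .
\end{equation}
Let $\C[G]_b$ be the space of polynomials of degree $b$ on $G$. There is a covariant of degree $b$ and order $r$ if and only if $S_r$ occurs in $\C[G]_b$. In that case the action of $-\mathrm{id}$ shows that $r\equiv d\cdot b \bmod 2$.
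\end{say}

\begin{say}[Restricting the equations to lines]\label{restrict}
Set $M=\Hom(U,V)$. We identify $P\in M$ with the pair $(x,v)=(P(e_0),P(e_1))$. Consider the $\GL(U)$-equivariant morphism
$$
\Phi:M\to S:=\bigoplus_{i=1}^cS_{d_i},\qquad P\mapsto (F_1\circ P,\ldots,F_c\circ P),
$$
and its scheme-theoretic fiber $Z=\Phi^{-1}(0)$. Every component of every fiber of $\Phi$ has dimension at least
$$
\delta:=\dim M-\dim S=n+1+\iota_X .
$$
The coefficients of $u_0^{d_i}$ and $u_0^{d_i-1}u_1$ in $F_i\circ P$ are $F_i(x)$ and $dF_i(x)(v)$. Let $Y\subset M$ be the subscheme defined by these $2c$ polynomials. The additive group $\Ga$ acts on $Y$ by $(x,v)\mapsto(x,v+sx)$.
\end{say}

\begin{Lemma}\label{Y}
The scheme $Y$ is integral and normal, and $R(X)\cong\C[Y]^{\Ga}$. Under this isomorphism, $R_{m,t}$ consists of the invariants of degree $t-m$ in $x$ and $m$ in $v$.
\end{Lemma}

\begin{proof}
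The open subset $\{x\neq 0\}$ of $Y$ is the tangent bundle of $\widehat X\setminus\{0\}$. It is smooth and irreducible of dimension $2n+2=\dim M-2c$. Its complement has dimension $N+1\leq 2n$, because $c<n$. Hence $Y$ is an irreducible complete intersection that is smooth in codimension one. So it is integral and normal, and every regular function on $\{x\neq 0\}$ extends to $Y$.

The fiber of $T_X(-1)$ at $[x]$ is $T_x\widehat X/\C x$. Therefore a $\Ga$-invariant function on $\{x\neq 0\}$ of degree $m$ in $v$ is the same as a section of the pullback of $\Sym^m\big(\Omega^1_X(1)\big)$ to $\widehat X\setminus\{0\}$. Those of degree $t-m$ in $x$ are the sections of $\Sym^m\big(\Omega^1_X(1)\big)\otimes\sO_X(t-m)$ on $X$.
\end{proof}

\begin{say}[The scheme $W$]\label{W}
The scheme $W$ of Theorem \ref{ring} is the fiber product of $\Phi$ with the morphism
$$
G\times S_1\to S,\qquad (g,\ell)\mapsto(\ell^2g_1,\ldots,\ell^2g_c).
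$$
We define it in this way whatever the dimension of $F(X)$. Its closed subscheme $\{\ell=0\}$ is $Z\times G$. Let $W^*$ be the complementary open subscheme.

The group $\Gamma=\GL(U)\times\C^*$ acts on $M\times G\times S_1$ on the right by
$$
(P,g,\ell)\cdot(\gamma,\mu)=\big(P\circ\gamma,\ \mu^{-2}g\circ\gamma,\ \mu\,\ell\circ\gamma\big),
$$
preserving $W$ and $W^*$. We say that a function has \emph{type} $(m,t)$ if it is semi-invariant under $\Gamma$ with character
$$
(\gamma,\mu)\mapsto(\det\gamma)^{t-m}\mu^{t-2m}.
$$
Consider a nonzero $\SL(U)$-invariant of degree $a$ in $P$, $b$ in $g$ and $k$ in $\ell$. The factor $\C^*$ acts on it with weight $k-2|b|$. The scalars of $\GL(U)$ act with weight $a+d\cdot b-2|b|+k$. So it has type $(m,t)$ if and only if
\begin{equation}\label{eq:weights}
a=t-d\cdot b\qquad\text{and}\qquad k=t-2m+2|b| .
\end{equation}
\end{say}

\begin{Lemma}\label{transfer}
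The scheme $W^*$ is integral, and $R(X)\cong\sO(W^*)^{\SL(U)}$. Under this isomorphism, $R_{m,t}$ consists of the functions of type $(m,t)$.
\end{Lemma}

\begin{proof}
Consider the equivariant morphism $\ell:W^*\to S_1\setminus\{0\}$. The equations $F_i\circ P=u_1^2g_i$ say that $P\in Y$, and express the coefficients of $g_i$ as polynomials in $P$. So the fiber over $u_1$ is isomorphic to $Y$.

The group $\SL(U)$ acts transitively on $S_1\setminus\{0\}$, and the orbit map has sections locally in the Zariski topology. The stabilizer of $u_1$ is $\Ga$, acting on $Y$ as in Paragraph \ref{restrict}. Hence $W^*$ is a Zariski locally trivial bundle with fiber $Y$, and restriction to this fiber gives $\sO(W^*)^{\SL(U)}\cong\C[Y]^{\Ga}$. The first statement now follows from Lemma \ref{Y}.

The group $\Gamma$ is generated by its normal subgroup $\SL(U)$ and the elements $\big(\mathrm{diag}(\alpha,\beta),\beta^{-1}\big)$. Such an element preserves $Y$, where it acts by $(x,v)\mapsto(\alpha x,\beta v)$. The character defining type $(m,t)$ takes the value $\alpha^{t-m}\beta^m$ on it. This proves the second statement.
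\end{proof}

\section{Lines through a general point}\label{sec:lines}

In this section we prove that condition \eqref{eq:crit} is necessary. We first extend functions across $\{\ell=0\}$ wherever $\Phi$ is flat.

\begin{Lemma}\label{extension}
Let $M'\subset M$ be a $\GL(U)$-stable open subset on which $\Phi$ is flat, and suppose that $Z'=Z\cap M'$ is nonempty. Let $W'\subset W$ be the preimage of $M'$, and let $\sI\subset\sO_{W'}$ be the ideal generated by the two coefficients of $\ell$. Then:
\begin{enumerate}
\item $W'$ is integral, and the restriction $\sO(W')\to\sO(W'\cap W^*)$ is an isomorphism.
\item For every $k\geq 0$ there is a $\Gamma$-equivariant isomorphism
$$
H^0(W',\sI^k/\sI^{k+1})\ \cong\ \sO(Z')\otimes\C[G]\otimes\C[S_1]_k .
$$
\end{enumerate}
\end{Lemma}

\begin{proof}
By base change, $W'\to G\times S_1$ is flat. So the two coefficients of $\ell$ form a regular sequence at every point of their zero scheme $Z'\times G$. This gives (2) by \cite[Theorem 16.2]{Ma}. It also shows that $\sO_{W'}$ has depth at least two along $Z'\times G$. Therefore functions extend uniquely across $Z'\times G$, and no associated point of $W'$ lies on it. The complement $W'\cap W^*$ is open in the integral scheme $W^*$, so $W'$ is integral.
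\end{proof}

The group $\GL(U)$ acts rationally on $\sO(Z')$. We write $\sO(Z')_a$ for the part of degree $a\in\Z$ in $P$. Since $Z'$ is only an open subset of $Z$, its functions need not be restrictions of polynomials. The next lemma says that, for a suitable $Z'$, they have the weights of polynomials. This is where we use that $X$ is Fano.

\begin{Lemma}\label{polynomial}
There is an open subset $M'$ as in Lemma \ref{extension} with the following property: if $S_e$ occurs in the $\SL(U)$-module $\sO(Z')_a$, then $e\leq a$.
\end{Lemma}

\begin{proof}
There is a dense open subset $X^\circ\subset X$ such that every line $L\subset X$ meeting $X^\circ$ has globally generated normal bundle \cite[II.3.10, II.3.11]{Ko}. For such a line,
$$
h^0\big(L,N_{L/X}(-1)\big)=\deg N_{L/X}=\iota_X-2 .
$$
So the lines through a point of $X^\circ$ form a family of dimension at most $\iota_X-2$. This family is empty if $\iota_X=1$.

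Let $\widehat X^\circ\subset\widehat X\setminus\{0\}$ be the preimage of $X^\circ$, and consider the open subscheme
$$
Z_1=\{(x,v)\in Z\ |\ x\in\widehat X^\circ\}.
$$
It is nonempty, since it contains $\widehat X^\circ\times\{0\}$. Its fiber over $x$ consists of $\C x$, together with the vectors $v$ such that $x$ and $v$ span a line of $X$. This fiber has dimension at most $\max\{1,\iota_X\}=\iota_X$. Hence $Z_1$ has pure dimension $\delta$.

Let $M^\circ\subset M$ be the set of points at which the fiber of $\Phi$ has local dimension $\delta$. It is open, $\GL(U)$-stable, and contains $Z_1$. Since $M$ and $S$ are smooth, $\Phi$ is flat on $M^\circ$ \cite[Theorem 23.1]{Ma}. Set
$$
Z'=Z_1\cdot\GL(U)\qquad\text{and}\qquad M'=M^\circ\setminus(Z\setminus Z').
$$
Then $M'$ is open and $\GL(U)$-stable, and $Z\cap M'=Z'$.

As $\GL(U)$ is connected, it preserves each irreducible component of $Z'$. So each component meets $Z_1$. Moreover $Z'$ is a local complete intersection, and thus has no embedded points. It follows that the restriction $\sO(Z')\to\sO(Z_1)$ is injective.

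Now let $h\in\sO(Z')$ be nonzero, of degree $i$ in $x$ and $j$ in $v$. The scheme $Z_1$ is closed in $\widehat X^\circ\times V$, and is defined by equations that are homogeneous in $v$. So $\sO(Z_1)$ has no nonzero element of negative degree in $v$, and $j\geq 0$. Exchanging $e_0$ and $e_1$, which preserves $Z'$, we also get $i\geq 0$. Finally, a copy of $S_e$ in $\sO(Z')_a$ contains a nonzero function with $i+j=a$ and $i-j=e$. Hence $e\leq a$.
\end{proof}

\begin{Proposition}\label{vanishing}
If $R_{m,t}\neq 0$, then $G$ has a covariant satisfying \eqref{eq:crit}.
\end{Proposition}

\begin{proof}
Take $M'$ as in Lemma \ref{polynomial}. By Lemmas \ref{transfer} and \ref{extension}, there is a nonzero function $\varphi$ of type $(m,t)$ on the integral scheme $W'$. By Krull's intersection theorem, there is a largest $k\geq 0$ such that $\varphi$ is a section of $\sI^k$. The class of $\varphi$ modulo $\sI^{k+1}$ is a nonzero element of type $(m,t)$ of
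$$
\bigoplus_{a,b}\ \sO(Z')_a\otimes\C[G]_b\otimes\C[S_1]_k .
$$
Each summand is $\Gamma$-stable, so one of them contains a nonzero element of type $(m,t)$. For this summand, $a$, $b$ and $k$ satisfy \eqref{eq:weights}. Since the element is $\SL(U)$-invariant, there are submodules $S_e\subset\sO(Z')_a$ and $S_r\subset\C[G]_b$ such that $S_e\otimes S_r\otimes S_k$ has a nonzero invariant. By \eqref{eq:CG} and Lemma \ref{polynomial},
$$
|r-k|\ \leq\ e\ \leq\ a\ =\ t-d\cdot b. 
$$
\end{proof}

\section{The algebra of twisted symmetric differentials}\label{sec:algebra}

In this section we compute $R(X)$ when $F(X)$ has the expected dimension $\delta-4=n+\iota_X-3$. Since $n\geq 2$ and $\iota_X\geq 1$, this number is non-negative. By \cite[Th\'eor\`eme 2.1]{DM}, the scheme $F(X)$ is then nonempty, and it has the expected dimension if $X$ is general.

\begin{proof}[Proof of Theorem \ref{ring}]
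The maps of rank two in $Z$ form a $\GL(U)$-bundle over $F(X)$, which has dimension $\delta$. The maps of rank at most one in $Z$ form a set of dimension $n+2\leq\delta$. So $\dim Z=\delta$, and the open set $M^\circ$ in the proof of Lemma \ref{polynomial} contains the origin. Being stable under scalars, it is all of $M$. Thus $\Phi$ is flat.

It follows that $W$ is flat over $G\times S_1$ of relative dimension $\delta$. Its codimension in $M\times G\times S_1$ is therefore $\dim S$, which is the number of its equations. By Lemma \ref{extension} with $M'=M$, the scheme $W$ is integral and $\C[W]=\sO(W^*)$. Lemma \ref{transfer} now gives $R(X)\cong\C[W]^{\SL(U)}$. This ring is finitely generated because $\SL(U)$ is reductive.
\end{proof}

To state the dimension formula, let $w$ be a variable and set
$$
E_k(y)=\prod_{j=0}^k\big(1-y\,w^{k-2j}\big).
$$

\begin{Proposition}\label{dimension}
Suppose that $F(X)$ has the expected dimension. Then
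\begin{equation}\label{eq:dim}
\dim R_{m,t}=\sum_{b}\dim\big(\C[Z]_{t-d\cdot b}\otimes\C[G]_b\otimes S_{t-2m+2|b|}\big)^{\SL(U)},
\end{equation}
where terms with a negative index are zero. Moreover, $\dim R_{m,t}$ is the coefficient of $w^0q^{2m}z^t$ in
$$
\frac{1-w^2}{E_1(qz)^{N+1}\,E_1(q^{-1})}\ \prod_{i=1}^c\frac{E_{d_i}(q^{d_i}z^{d_i})}{E_{d_i-2}(q^{d_i+2}z^{d_i})}\ \in\ \Z[w^{\pm1}]((q^{-1}))[[z]].
$$
\end{Proposition}

\begin{proof}
By Lemma \ref{extension}, the graded ring of $\C[W]$ for the $\sI$-adic filtration is $\C[Z]\otimes\C[G]\otimes\C[S_1]$. This filtration is separated, since $\C[W]$ is a Noetherian domain. Taking elements of type $(m,t)$ is an exact functor, since $\Gamma$ is reductive. By \eqref{eq:weights}, only finitely many $(a,b,k)$ contribute, and we obtain \eqref{eq:dim}.

Equations \eqref{eq:weights} can be rewritten as
$$
t=a+d\cdot b,\qquad 2m=a+\sum_i(d_i+2)b_i-k .
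$$
So we assign the monomials $qz$, $q^{d_i+2}z^{d_i}$ and $q^{-1}$ to the coordinates of $P$, $g_i$ and $\ell$, respectively. The character of the symmetric algebra of $S_k$, with generators marked by $y$, is $1/E_k(y)$. The coefficients of the forms $F_i\circ P$ are a regular sequence, so they contribute the factors $E_{d_i}(q^{d_i}z^{d_i})$. Finally, the dimension of the invariants of an $\SL(U)$-module with character $\chi(w)$ is the constant term of $(1-w^2)\chi(w)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
One implication is Proposition \ref{vanishing}. Conversely, suppose that there is a covariant of degree $b$ and order $r$ satisfying \eqref{eq:crit}. Smooth complete intersections of multidegree $d$ in $\p^N$ form an irreducible family. By upper semicontinuity, we may assume that $X$ is general, so that \eqref{eq:dim} holds.

Set $a=t-d\cdot b$ and $e=|r-k|$. Then $0\leq e\leq a$. Since $r\equiv d\cdot b$ and $k\equiv t$ modulo $2$, we also have $e\equiv a\bmod 2$. Choose a line $L\subset X$, with affine cone $\widehat L$. The inclusion $\Hom(U,\widehat L)\subset Z$ gives a surjection of $\SL(U)$-modules
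$$
\C[Z]_a\ \longrightarrow\ \Sym^a(S_1\oplus S_1)\ \supset\ S_{\lceil a/2\rceil}\otimes S_{\lfloor a/2\rfloor}\ \cong\ S_a\oplus S_{a-2}\oplus\cdots .
$$
Hence $S_e$ occurs in $\C[Z]_a$. By \eqref{eq:CG}, the term of \eqref{eq:dim} indexed by $b$ is nonzero.
\end{proof}

The assumption on lines in Proposition \ref{dimension} is exactly what is needed.

\begin{Proposition}\label{converse}
Suppose that $\dim F(X)>n+\iota_X-3$. Then, for $m\gg 0$, the dimension of $R_{m,2m-2}$ is larger for $X$ than for a general complete intersection of the same multidegree in $\p^N$.
\end{Proposition}

\begin{proof}
Let $f:\p(\Omega^1_X)\to\mathbb{G}(1,N)$ send a tangent direction to the line it spans. Then $f^*\sO(1)$ has class $\zeta+2H$. The fiber of $f$ over $[L]$ is $L$ if $L\subset X$, and is finite otherwise. So $R^if_*=0$ for $i\geq 2$, and $R^1f_*$ commutes with restriction to fibers. Therefore the sheaf $\mathscr{E}=R^1f_*\sO(-2H)$ has support $F(X)$. For $m\gg0$, the Leray spectral sequence and Serre vanishing give
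$$
\dim R_{m,2m-2}=\chi\big(X,(\Sym^m\Omega^1_X)(2m-2)\big)+\chi\big(\mathscr{E}(m)\big).
$$
The first summand is constant in smooth families. The second is a polynomial in $m$ of degree $\dim F(X)$ with positive leading coefficient.
\end{proof}

\section{Pseudoeffective thresholds}\label{sec:threshold}

In this section we deduce Theorem \ref{threshold} from Theorem \ref{criterion}. Define
$$
\kappa=\inf\ \frac{d\cdot b+r}{|b|},
$$
where $(b,r)$ runs through the degrees and orders of the covariants of $G$ with $b\neq 0$.

\begin{Lemma}\label{kappa}
The infimum is attained, and it has the following value.
\begin{enumerate}
\item If $d_1\neq 3$, then $\kappa=d_1$.
\item If $d_1=3$ and $c=1$, then $\kappa=4$.
\item If $d_1=3$ and $c\geq 2$, then $\kappa=(4d_2-6)/(d_2-1)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We always have $\kappa\geq d_1$. Equality is attained by any covariant of order zero and positive degree that involves only $g_1$. If $d_1=2$ we take the scalar $g_1$ itself, and if $d_1\geq 4$ we take the discriminant of $g_1$. This proves (1). In case (2) we have $G=S_1$ and $\C[G]_b\cong S_b$, so $r=b$ for every covariant.

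In case (3), set $\theta=(d_2-3)/(d_2-1)\in[0,1)$. The claimed value is $3+\theta$. The resultant of $g_1$ and $g_2$ has degree $(d_2-2,1,0,\ldots,0)$ and order zero, so it attains this value.

For the lower bound, note that $\C[G]_b$ is a sum of modules $S_{b_1}\otimes S_j$ with $j\leq\sum_{i\geq2}(d_i-2)b_i$. So every covariant satisfies $r\geq b_1-\sum_{i\geq2}(d_i-2)b_i$. Since also $r\geq 0$, we get
$$
r\ \geq\ \theta\Big(b_1-\sum_{i\geq2}(d_i-2)b_i\Big).
$$
Therefore
$$
d\cdot b+r-(3+\theta)|b|\ \geq\ \sum_{i\geq2}\big(d_i-3-\theta(d_i-1)\big)b_i\ \geq\ 0,
$$
because $(d_i-3)/(d_i-1)\geq\theta$ for $i\geq 2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{threshold}]
Set $\tau=2\kappa/(\kappa+2)$. By Lemma \ref{kappa}, this is the number in the statement.

Suppose that $R_{m,t}\neq 0$, and take $b$, $r$ and $k$ as in \eqref{eq:crit}. Then $\kappa|b|\leq d\cdot b+r\leq t+k$. Since $\kappa\geq 2$ and $k\geq 0$,
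$$
\kappa(2m-t)\ =\ 2\kappa|b|-\kappa k\ \leq\ 2t+(2-\kappa)k\ \leq\ 2t .
$$
Thus $t\geq\tau m$. Now suppose that $\zeta+sH$ is pseudoeffective. As $\zeta+3H$ is ample and $H$ is nef, the class $\zeta+s'H$ is big for every rational $s'>s$. A multiple of it is then effective, so $s'\geq\tau$. Hence $s\geq\tau$.

Conversely, take a covariant attaining $\kappa$, of degree $b$ and order $r$. Set $t=d\cdot b+r$, which is even by Paragraph \ref{binary}, and $m=|b|+t/2$. Then \eqref{eq:crit} holds with $k=0$. So $R_{m,t}\neq 0$, and $t/m=\tau$.
\end{proof}

\section{Hypersurfaces}\label{sec:hyp}

In this section we specialize to $c=1$, so that $d$ and $b$ are integers. We end with two examples lying outside Assumptions \ref{ass}.

\begin{proof}[Proof of Corollary \ref{hyp}]
Part (1) is a case of Theorem \ref{threshold}.

By \cite{Yu}, a smooth hypersurface of degree $d\leq N$ in $\p^N$ satisfies $\dim F(X)=2N-d-3$, which is the expected dimension. So Theorem \ref{ring} and Proposition \ref{dimension} apply. If $n\geq 3$, then $\zeta$ and $H$ form a basis of the Picard group of $\p(\Omega^1_X)$. Its Cox ring $R(X)$ is finitely generated, so it is a Mori dream space by \cite[Proposition 2.9]{HK}. This proves (2).

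The flat morphism $W\to G$ is dominant, so $\C[G]^{\SL(U)}$ is a subring of $R(X)$. An invariant of degree $b$ has type $\big((d+2)b/2,\,db\big)$, which lies on the ray $(d+2)t=2dm$. Conversely, since $\Gamma$ is reductive, every element of $R_{m,t}$ is the restriction of a polynomial of type $(m,t)$ on $M\times G\times S_1$. If $(d+2)t=2dm$, then \eqref{eq:weights} gives $2a+dk=0$ for each homogeneous component. So $a=k=0$, and the polynomial involves only $g$. This proves (3).

The anti-canonical class of $\p(\Omega^1_X)$ is $n\zeta+2(n+2-d)H$. By (1), for $d\geq 4$ it is pseudoeffective if and only if $(n+2-d)(d+2)\geq nd$, that is, $d^2\leq 2n+4$. This proves (4).
\end{proof}

For small $d$, Theorem \ref{criterion} takes a very explicit form. Set $j=2m-t$. As $R_{m,t}\neq 0$ for $j\leq 0$, only the case $j>0$ needs to be discussed.

\begin{say}[Cubics]
Let $d=3$ and $n\geq 2$. Every covariant has $r=b$. For $b=\lceil j/2\rceil$, condition \eqref{eq:crit} reads $t\geq j+2\lceil j/2\rceil$. Since $t\equiv j\bmod 2$, this is equivalent to $t\geq 2j$. Together with Theorem \ref{threshold}, we get
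$$
R_{m,t}\neq 0\iff 3t\geq 4m .
$$
The rational map $\p(\Omega^1_X)\dashrightarrow X$ sending a tangent line to its third point of intersection with $X$ is given by elements of $R_{3,4}$. For a cubic surface $T_X\cong\Omega^1_X(1)$, so $T_X(s)$ is pseudoeffective exactly when $s\geq 1/3$. This sharpens the result of \cite{HLS} recalled in Paragraph \ref{known}.
\end{say}

\begin{say}[Quartics]
Let $d=4$ and $n\geq 3$. The covariants of degree $b$ of a binary quadratic form have orders $2b,2b-4,\ldots$. For $b=\lceil j/2\rceil$, condition \eqref{eq:crit} can be met exactly when:
\begin{enumerate}
\item[-] $t\geq 2j$, if $j\equiv 0\bmod 4$;
\item[-] $t\geq 2j+2$, if $j\equiv 2\bmod 4$;
\item[-] $t\geq 2j+3$, if $j$ is odd.
\end{enumerate}
Larger values of $b$ require $t\geq 2j+4$, and give nothing new. Hence $R_{m,t}\neq 0$ if and only if $3t\geq 4m+2$ or $(m,t)$ is an integer multiple of $(6,8)$. The section in $R_{6,8}$ is the discriminant of $g$, and vanishes on the divisor of bitangent lines. Its slope $4/3$ is also the threshold found in \cite{GO} for quartic K3 surfaces of Picard number one.
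\end{say}

\begin{Remark}
The Fano assumption cannot be removed from Theorems \ref{criterion} and \ref{threshold}. Let $X\subset\p^3$ be a smooth quintic surface. Then $(\zeta+sH)^3=5(3s^2+3s-10)$, which is positive for $s=7/5$. For $m,t\geq 1$, Serre duality and \cite{Sch} give
$$
h^2\big(X,(\Sym^m\Omega^1_X)(t)\big)=\dim R_{m,1-m-t}=0 .
$$
By Riemann--Roch, $\tau(X)\leq 7/5$, whereas $2d/(d+2)=10/7$. We do not determine the threshold outside the Fano range.
\end{Remark}

\begin{Remark}
The assumption $n>c$ cannot be removed from Proposition \ref{dimension}. Let $X\subset\p^4$ be a smooth intersection of two quadrics. For $(m,t)=(2,3)$, the right-hand side of \eqref{eq:dim} equals $10$. However, $(\Sym^2\Omega^1_X)(3)$ has Euler characteristic $11$, and its $H^2$ is dual to $R_{2,-2}=0$. So $\dim R_{2,3}\geq 11$. The reason is that $\{x=0\}$ is a divisor in $Y$ in this case, so the proof of Lemma \ref{Y} does not apply.
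\end{Remark}

\end{document}
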